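\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[top=3.5cm,bottom=3.5cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}

\title[Vertex-transitive graphs with one slowly growing ball]{The structure of vertex-transitive graphs with one slowly growing ball}
\author{Claude}
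\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Write $\beta(n)$ for the size of a ball of radius $n$ in a vertex-transitive graph. Tessera and Tointon showed that if $\beta(3n)\le K\beta(n)$ for one large $n$, then the automorphism group acts virtually nilpotently on a quotient with fibres of diameter $O_K(n)$. They later replaced $3n$ by $2n$, and conjectured that $(1+\varepsilon)n$ should suffice for every $\varepsilon>0$. We prove the structure theorem with $3n/2$. With $2n$ we obtain the optimal bounds on the rank and index of the nilpotent subgroup and on the size of the vertex stabilisers. We also show that doubling implies tripling at every radius $n\ge2$ with a polynomial loss, in place of a doubly exponential one. Finally, we disprove the conjecture: for every large $n$ there is a Cayley graph of a non-amenable group with $\beta(\lceil1.001n\rceil)\le131\beta(n)$.
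\end{abstract}

\tableofcontents

\section{Introduction}

This paper asks how little one needs to know about the volumes of balls in a vertex-transitive graph in order to conclude that the graph is almost nilpotent. All our graphs are connected and locally finite, and $\beta_\Gamma(n)$ denotes the number of vertices in a ball of radius $n$ in the vertex-transitive graph $\Gamma$. We begin with simplified statements, and give the full versions in Section~\ref{sec:detail}.

Gromov \cite{gromov} proved that groups of polynomial growth are virtually nilpotent, and Trofimov \cite{trof} extended this to vertex-transitive graphs. Breuillard, Green and Tao \cite{bgt} showed that for groups it is enough to compare two concentric balls at a single large scale. Tessera and Tointon did the same for graphs. To state their result, recall that a \emph{$(1,C)$-quasi-isometry} is a map that changes distances by at most $C$ and has $C$-dense image.

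\begin{theorem}[Tessera--Tointon {\cite[Theorem 1.3]{tt}}]\label{thm:tt.simple}
Let $K\ge1$, and let $n$ be sufficiently large in terms of $K$. Every vertex-transitive graph $\Gamma$ with $\beta_\Gamma(3n)\le K\beta_\Gamma(n)$ is $(1,O_K(n))$-quasi-isometric to a locally finite Cayley graph of a group having a nilpotent normal subgroup whose rank, step and index are $O_K(1)$.
\end{theorem}

The same authors subsequently weakened the hypothesis to $\beta_\Gamma(2n)\le K\beta_\Gamma(n)$. They did so by showing that for $n\ge8K^4$ this implies $\beta_\Gamma(3n)\le\exp(\exp(O(K^4)))\beta_\Gamma(n)$ \cite[Corollary 1.3]{ttD}. They conjectured that, for every $\varepsilon>0$ and all large $n$,
\begin{equation}\label{eq:conj}
\beta_\Gamma(\lceil(1+\varepsilon)n\rceil)\le K\beta_\Gamma(n)\quad\Longrightarrow\quad\beta_\Gamma(3n)\ll_{K,\varepsilon}\beta_\Gamma(n),
\end{equation}
and more generally that this holds in locally compact groups \cite[Conjecture 1.5]{ttD}. They proposed the radius $2n-1$, and the case of finitely generated groups, as first targets. As far as we know, $2n$ has remained the smallest radius known to work.

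Our main result weakens the hypothesis of Theorem~\ref{thm:tt.simple} further, and also sharpens its conclusion. A group is \emph{$d$-nilpotent} if it has a central series with at most $d$ factors, all of them cyclic; its rank, step and Hirsch length are then at most $d$. We write $g(d)$ for the largest order of a finite subgroup of $\GL_d(\Z)$.

\begin{theorem}[main result, simple form]\label{thm:simple}
Let $K\ge1$, and let $n$ be sufficiently large in terms of $K$. Suppose that $\Gamma$ is a vertex-transitive graph with
\[
\beta_\Gamma(\lceil3n/2\rceil)\le K\beta_\Gamma(n).
\]
Then $\Gamma$ is $(1,O_K(n))$-quasi-isometric to a locally finite Cayley graph of a group having a normal $d$-nilpotent subgroup of index at most $g(d)$, where $d=\lfloor8\log_2K\rfloor$. If $\beta_\Gamma(2n)\le K\beta_\Gamma(n)$ then we may take $d=\lfloor\log_2K\rfloor$.
\end{theorem}

A bound of the form $O(\log K)$ on the rank, with $K$ the parameter of an approximate group, goes back to \cite[\S10]{bgt}. Jing and Tran \cite{jt} have recently announced the sharp rank bound in terms of that parameter. Our $K$ is the growth ratio of the ball itself, and in passing from a ball to an approximate group one loses at least a power of it. The bound $g(d)$ on the index is due to Mann \cite[Theorem 9.8]{mann} for groups of polynomial growth. Tessera and Tointon \cite{ttB} obtained a $d$-nilpotent subgroup of index at most $g(d)$ under a different hypothesis, namely $\beta_\Gamma(n)\le\varepsilon_dn^{d+1}\beta_\Gamma(1)$.

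One would like to replace $3/2$ in Theorem~\ref{thm:simple} by an arbitrary ratio greater than $1$, as \eqref{eq:conj} would allow. This turns out to be impossible.

\begin{theorem}\label{thm:counter}
For every sufficiently large $n\in\N$ there is a group containing a non-abelian free subgroup, with a finite symmetric generating set $S\ni1$, such that
\[
|S^{\lceil1.001n\rceil}|\le131|S^n|.
\]
\end{theorem}

The corresponding Cayley graphs have exponential growth, so none of them is quasi-isometric to a virtually nilpotent group. By Theorem~\ref{thm:tt.simple}, their ratios $|S^{3n}|/|S^n|$ must tend to infinity with $n$. Thus \eqref{eq:conj} holds for $\varepsilon\ge1/2$, as we shall see in Theorem~\ref{thm:growth}, and fails for $\varepsilon\le1/1000$, even for finitely generated groups. We have not optimised the second constant, and we do not know the critical value of $\varepsilon$.

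Our methods also give the following improvement of \cite[Corollary 1.3]{ttD}.

\begin{theorem}\label{thm:poly}
There is an absolute constant $C$ such that if $\Gamma$ is a vertex-transitive graph and $\beta_\Gamma(2n)\le K\beta_\Gamma(n)$ for some $n\ge2$, then $\beta_\Gamma(3n)\le(2K)^C\beta_\Gamma(n)$.
\end{theorem}

The range of $n$ is best possible: for $n=1$, consider $F*\langle x\rangle$ with generating set $F\cup\{x^{\pm1}\}$, where $F$ is a large finite group.

\begin{remark*}
Our passage from the radius $3n/2$ to the radius $3n$ is elementary and effective. It can therefore be combined with any effective form of Theorem~\ref{thm:tt.simple}; effective forms of the underlying results on approximate groups have been given by Gupta \cite{gupta} and announced in \cite{jt}. Our proof of the sharp bounds uses compactness, and gives explicit values neither for the lower bound on $n$ nor for the constant in $O_K(n)$.
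\end{remark*}

\subsection*{Notation}
Both $X\ll_KY$ and $X=O_K(Y)$ mean that $X$ is at most $Y$ times a constant depending only on $K$. Without a subscript, the constant is absolute. We write $B(x,r)$ for the closed ball of radius $r$ about a vertex $x$, and $G_x$ for the stabiliser of $x$ in a group $G$.

\section{Detailed statement of results}\label{sec:detail}

Let $G<\Aut(\Gamma)$ be transitive and let $H\lhd G$. The graph $\Gamma/H$ has as its vertices the orbits of $H$, called \emph{fibres}, and two distinct fibres are adjacent if some edge of $\Gamma$ joins them. The group $G$ permutes the fibres transitively, so they are isometric to one another. A path in $\Gamma/H$ can be lifted to $\Gamma$ starting at any point of its initial fibre. We will use the following form of Theorem~\ref{thm:tt.simple}.

\begin{theorem}[{\cite[Theorem 2.3]{tt}}]\label{thm:tt}
Let $K\ge1$, let $n$ be sufficiently large in terms of $K$, and suppose that $\beta_\Gamma(3n)\le K\beta_\Gamma(n)$. Then every transitive $G<\Aut(\Gamma)$ has a normal subgroup $H$, with orbits of diameter $O_K(n)$, such that $G/H$ is finitely generated, acts faithfully on $\Gamma/H$ with stabilisers of order $O_K(1)$, and has a nilpotent normal subgroup of rank, step and index $O_K(1)$.
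\end{theorem}

\begin{theorem}[main result, detailed form]\label{thm:main}
For each $K\ge1$ there is $n_0=n_0(K)$ with the following property. Let $\Gamma$ be a vertex-transitive graph with a base vertex $e$, let $n\ge n_0$, and suppose that either
\begin{enumerate}[label=(\alph*)]
\item $\beta_\Gamma(\lceil3n/2\rceil)\le K\beta_\Gamma(n)$ and $d=\lfloor8\log_2K\rfloor$; or
\item $\beta_\Gamma(2n)\le K\beta_\Gamma(n)$ and $d=\lfloor\log_2K\rfloor$.
\end{enumerate}
Then every transitive $G<\Aut(\Gamma)$ has a normal subgroup $H$ such that
\begin{enumerate}[label=(\roman*)]
\item the fibres of $\Gamma\to\Gamma/H$ have diameter $O_K(n)$;
\item $G/H$ acts faithfully on $\Gamma/H$;
\item $G/H$ has a normal $d$-nilpotent subgroup of index at most $g(d)$;
\item the elements of $G/H$ that move $H(e)$ a distance at most $1$ form a finite symmetric generating set;
\item the vertex stabilisers of $G/H$ in $\Gamma/H$ have order at most $g(d)$; and
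\item $\Gamma$ is $(1,O_K(n))$-quasi-isometric to the Cayley graph of $G/H$ with respect to the set in \textup{(iv)}.
\end{enumerate}
\end{theorem}

\begin{remark*}
In case (b) the three bounds in (iii) and (v) are attained simultaneously whenever $2^d<K<2^{d+1}$. Let $F<\GL_d(\Z)$ have order $g(d)$, let $\Gamma$ be a Cayley graph of $\Z^d$ with an $F$-invariant generating set, and let $G=\Z^d\rtimes F$. Then $\beta_\Gamma(2n)/\beta_\Gamma(n)\to2^d$. The group $G$ has no non-trivial finite normal subgroup, so $H$ must be trivial, and the largest nilpotent normal subgroup of $G$ is $\Z^d$. The same graphs show that in case (a) the value of $d$ is optimal up to a constant factor.
\end{remark*}

The first step towards Theorem~\ref{thm:main} is the following growth estimate. Its second part, with $j=\lfloor n/2\rfloor$ and $r=3$, gives Theorem~\ref{thm:poly}.

\begin{theorem}\label{thm:growth}
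Let $\Gamma$ be a vertex-transitive graph, let $K\ge1$, and let $n,r\in\N$.
\begin{enumerate}[label=(\roman*)]
\item If $n\ge16K^2$ and $\beta_\Gamma(\lceil3n/2\rceil)\le K\beta_\Gamma(n)$, then $\beta_\Gamma(rn)\le(2K)^{O(K^2r)}\beta_\Gamma(n)$.
\item If $1\le j\le n$ and $\beta_\Gamma(\lceil3n/2\rceil+j)\le K\beta_\Gamma(n)$, then $\beta_\Gamma(rn)\le(2K)^{O(rn/j)}\beta_\Gamma(n)$.
\end{enumerate}
\end{theorem}

We prove Theorem~\ref{thm:growth} in Section~\ref{sec:growth}, and Theorem~\ref{thm:main} in Sections~\ref{sec:nilp}--\ref{sec:proof}. Sections~\ref{sec:prog} and~\ref{sec:counter} prove Theorem~\ref{thm:counter} and can be read independently.

\section{Growth of large balls}\label{sec:growth}

In this section $G=\Aut(\Gamma)$, with the topology of pointwise convergence, and $S=\{g\in G:d(g(e),e)\le1\}$. For $r\ge1$ the set $S^r$ consists of the elements that move $e$ a distance at most $r$. If $\mu$ is the left Haar measure with $\mu(G_e)=1$, then $\mu(S^r)=\beta_\Gamma(r)$ \cite[Lemmas 3.4 and 4.8]{tt}. Note that $\mu(Y)\le|Y(e)|$ for every Borel set $Y\subset G$.

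The proof of the next lemma combines the dependent random choice behind the Balog--Szemer\'edi--Gowers theorem \cite{gowers,ssv} with the counting argument of \cite[Proposition 4.5]{tao}. We work in the graph, which avoids any assumption of unimodularity.

\begin{lemma}\label{lem:V}
Suppose that $k\ge n/2$ and $\beta_\Gamma(n+k)\le K\beta_\Gamma(n)$. Then there are a compact open symmetric set $V\subset G$ containing the identity, and a set $X\subset G$ with $|X|\le8K^2$, such that $S^k\subset XV$ and $|V^j(e)|\le(2K)^{27j}\beta_\Gamma(n)$ for every $j\in\N$.
\end{lemma}

\begin{proof}
Write $N=\beta_\Gamma(n)$, $A=B(e,n)$ and $D(x)=B(x,n+k)$. Given $x\in A$, some vertex $z$ lies within $k$ of both $e$ and $x$. Then $B(z,n)\subset D(e)\cap D(x)$, so
\begin{equation}\label{eq:overlap}
|D(e)\cap D(x)|\ge N\qquad(x\in A).
\end{equation}
Call vertices $x,x'$ \emph{linked} if $|D(x)\cap D(x')|\ge N/(16K^2)$, and call them \emph{close} if at least $N/(4K)$ vertices are linked to both. These relations are symmetric and $G$-invariant. Since $\sum_{x'}|D(x)\cap D(x')|\le K^2N^2$, each vertex is linked to at most $16K^4N$ vertices. Hence each vertex is close to at most $2^{10}K^9N$ vertices.

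Choose $y\in D(e)$ uniformly at random. Put $A_y=A\cap D(y)$, and let $b_y$ be the number of ordered unlinked pairs in $A_y$. By \eqref{eq:overlap} we have $\mathbb E|A_y|\ge N/K$, whilst $\mathbb Eb_y\le N^2/(16K^2)$. Thus $\mathbb E(|A_y|^2-8b_y)\ge N^2/(2K^2)$, and we may fix $y$ with $|A_y|\ge N/(2K)$ and $b_y\le|A_y|^2/8$. Let $E$ consist of those elements of $A_y$ that are linked to at least three quarters of $A_y$. Then $|E|\ge|A_y|/2\ge N/(4K)$, and any two elements of $E$ are close. Moreover, $e\in E$ by \eqref{eq:overlap}.

Put $\gamma=2^{-7}K^{-3}$ and
\[
V=\{g\in G:|gE\cap E|\ge\gamma N\}.
\]
This set is symmetric and contains the identity. It is compact and open, being a finite union of cosets of the pointwise stabiliser of $E$. Let $X\subset S^k$ be maximal subject to $x^{-1}x'\notin V$ for all distinct $x,x'\in X$, so that $S^k\subset XV$. The sets $xE$ with $x\in X$ lie in $D(e)$. If there were $t=\lceil8K^2\rceil\le9K^2$ of them, their union would have size at least $tN/(4K)-\binom t2\gamma N>KN$, which is impossible. Hence $|X|\le8K^2$.

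Finally, let $g=v_1\cdots v_j\in V^j$, and write $g_i=v_1\cdots v_i$ and $g_0=1$. There are at least $(\gamma N)^j$ ways to choose vertices $x_i\in g_{i-1}E\cap g_iE$ for $i=1,\ldots,j$. Consecutive terms of the sequence $e,x_1,\ldots,x_j,g(e)$ lie in a common translate of $E$, and so are close. Counting such sequences gives $|V^j(e)|(\gamma N)^j\le(2^{10}K^9N)^{j+1}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth} (i)]
We use a variant of the pigeonhole argument of \cite[\S3]{ttD}. Apply Lemma~\ref{lem:V} with $k=\lceil n/2\rceil$, and put $M=|X|\le k$ and $\delta=\lfloor k/M\rfloor\ge n/(4M)$. The sets
\[
X_i=\{x\in X:xV\cap S^{i\delta}\ne\varnothing\}\qquad(0\le i\le M)
\]
are non-empty and nested, so $X_i=X_{i+1}$ for some $i<M$. This gives $S^\delta S^{i\delta}\subset X_iV\subset S^{i\delta}V^2$. By induction, $S^{t\delta}S^{i\delta}\subset S^{i\delta}V^{2t}\subset XV^{2t+1}$ for every $t\in\N$. Taking $t=4Mr$ gives $\beta_\Gamma(rn)\le M|V^{8Mr+1}(e)|$, as required.
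\end{proof}

For the second part we show that conjugation by a short element changes $V$ very little.

\begin{proof}[Proof of Theorem~\ref{thm:growth} (ii)]
Apply Lemma~\ref{lem:V} with $k=\lceil n/2\rceil+j$, and write $B=S^{\lceil n/2\rceil}$ and $U=V^8$. Fix $z\in S^j$, and put $W=V^2\cap zV^2z^{-1}$.

Both $B$ and $Bz$ lie in $XV$, so $B$ is covered by the sets $B\cap xV\cap x'Vz^{-1}$ with $x,x'\in X$. If $y$ and $b$ lie in the same one of these sets then $y^{-1}b\in W$. Hence $B\subset YW$ for some $Y\subset B$ with $|Y|\le|X|^2$, and so
\[
S^n\subset BB^{-1}\subset YW^2Y^{-1}.
\]
For $y\in B$ we have $S^ny^{-1}\subset S^{n+k}$, so right translation by $y^{-1}$ multiplies $\mu$ by at most $K$. It follows that $\mu(W^2)\ge(2K)^{-O(1)}\beta_\Gamma(n)$.

We now use Ruzsa's covering argument. Let $Z_z\subset U^2$ be maximal such that the sets $uW^2$ with $u\in Z_z$ are disjoint. These sets lie in $V^{20}$, so $|Z_z|\le(2K)^{O(1)}$. By maximality, $U^2\subset Z_zW^4\subset Z_z(U\cap zUz^{-1})$. In particular $U^2\subset Z_zU$ and $Uz\subset Z_zzU$, and hence
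\[
UzU\subset Z_zzZ_zU.
\]
Choosing a point of $S^j$ in each set $xV$ that meets $S^j$, we have $S^j\subset X'U$ for some $X'\subset S^j$ with $|X'|\le|X|$. Letting $z$ range over $X'$, we obtain $US^j\subset ZU$ with $|Z|\le(2K)^{O(1)}$. By induction $S^{tj}\subset US^{tj}\subset Z^tU$, so $\beta_\Gamma(tj)\le|Z|^t|U(e)|$. Now take $t=\lceil rn/j\rceil$.
\end{proof}

\section{Doubling in virtually nilpotent groups}\label{sec:nilp}

We start with Mann's theorem \cite[Theorem 9.8]{mann}. We include the short proof because we need the statement in terms of Hirsch length.

\begin{lemma}\label{lem:mann}
Let $G$ be a finitely generated virtually nilpotent group of Hirsch length $h$, and let $F$ be its largest finite normal subgroup. Then $G/F$ has a torsion-free nilpotent normal subgroup of index at most $g(h)$.
\end{lemma}

\begin{proof}
We may assume that $F$ is trivial. The largest nilpotent normal subgroup $N$ of $G$ is then torsion-free and of finite index; let $c$ be its step. The group $G$ acts on the direct sum of the upper central factors of $N$, which is isomorphic to $\Z^h$. The kernel $N'$ of this action contains $N$, and $N$ lies in the $c$th term of the upper central series of $N'$. By Baer's theorem, $\gamma_{c+1}(N')$ is finite. It is normal in $G$, and hence trivial. Thus $N'=N$, and $G/N$ embeds in $\GL_h(\Z)$.
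\end{proof}

We will use two inequalities for a simply connected nilpotent Lie group of dimension $h\ge1$ with Haar measure $\vol$. The first is the Brunn--Minkowski inequality (see \cite{jtz}): if $\cE$ and $\cB$ are non-empty and each is open or compact, then
\begin{equation}\label{eq:BM}
\vol(\cE\cB)^{1/h}\ge\vol(\cE)^{1/h}+\vol(\cB)^{1/h}.
\end{equation}
The second is the sharp form of Young's inequality,
\begin{equation}\label{eq:Young}
\|f_1*f_2\|_2^2\le(4/3^{3/2})^h\|f_1\|_{4/3}^2\|f_2\|_{4/3}^2.
\end{equation}
This is due to Beckner \cite{beckner} for $\R$. It extends to nilpotent groups by induction, using a central one-parameter subgroup and Minkowski's inequality; see \cite{nielsen}. The idea of bounding the dimension by means of measure doubling in a limiting Lie group comes from \cite[\S10]{bgt}.

\begin{prop}\label{prop:dim}
Let $K\ge1$, $h,I\in\N$ and $\theta\in\{\frac12,1\}$, and let $n$ be sufficiently large in terms of these. Let $G$ be a group with a finite symmetric generating set $S\ni1$, and with a torsion-free nilpotent normal subgroup $N$ of Hirsch length $h$ and index at most $I$. Suppose that some non-empty $E\subset S^n$ satisfies $|ES^{\lceil\theta n\rceil}|\le K|E|$. Then $2^h\le K$ if $\theta=1$, and $2^h\le K^8$ if $\theta=\frac12$.
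\end{prop}

\begin{proof}
It suffices to prove the inequality given a sequence of examples with $n\to\infty$. We suppress the index of the sequence and pass to subsequences freely.

Write $k=\lceil\theta n\rceil$, $B_r=S^r\cap N$ and $T=B_{2I+1}$. Every coset of $N$ meets $S^I$. Cutting words into pieces and inserting coset representatives therefore gives
\begin{equation}\label{eq:cut}
B_{r+r'}\subset B_{r+I}B_{r'+I},\qquad B_r\subset T^r.
\end{equation}
Right multiplication by $B_k$ preserves each coset of $N$. Hence for some $u\in S^I$ the set $E'=uE\cap N\subset B_{n+I}$ is non-empty and satisfies $|E'B_k|\le K|E'|$.

Embed $N$ in its real Mal'cev completion, which we identify with its Lie algebra via the exponential map. Let $\Omega$ be the convex hull of all iterated Lie brackets, of length at least $1$, of elements of the dilate $nT$. This is a symmetric convex body with $[\Omega,\Omega]\subset\Omega$. The Baker--Campbell--Hausdorff formula gives
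\begin{equation}\label{eq:BCH}
T^r\subset O_h\big(r/n+(r/n)^h\big)\,\Omega.
\end{equation}
By John's theorem we may identify the Lie algebra with $\R^h$ so that $\Omega$ lies between the Euclidean balls of radii $1$ and $\sqrt h$. The structure constants are then bounded. We may thus assume that the group laws converge locally uniformly to that of a simply connected nilpotent Lie group $\mathcal L$, with underlying space $\R^h$.

We may also assume that $B_{\lceil n/2\rceil}$, $B_n$ and $nT$ converge in the Hausdorff metric to compact symmetric sets $\cB_{1/2}$, $\cB_1$ and $\cT$. By \eqref{eq:cut} and \eqref{eq:BCH}, changing the radii by $O(1)$ does not affect these limits, and $\cB_1=\cB_{1/2}^2$. Since each $\Omega$ contains the unit ball, $\cT$ generates the Lie algebra of $\mathcal L$. Moreover, if $v_1,\ldots,v_m\in\cT$ and $\sum|s_i|\le1/(2I+1)$, then the product $(s_1v_1)\cdots(s_mv_m)$ lies in $\cB_1$, being a limit of products $\prod t_i^{\lfloor s_in\rfloor}$ with $t_i\in T$. Chow's theorem therefore shows that $\cB_1$ has non-empty interior.

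Let $\nu$ and $\nu'$ be weak limits of the counting measures on $E'$ and $E'B_k$, both divided by $|E'|$. Then $\nu$ is a probability measure on $\cB_1$. The measure $\nu'$ has mass at most $K$, and dominates the right translate of $\nu$ by each $b\in\cB_\theta$. Fix $\eta>0$, and choose a compact identity neighbourhood $\mathcal C$ with $\vol(\mathcal C\cB_1)\le(1+\eta)\vol(\cB_1)$. Let $\phi\ge0$ be a continuous function of integral $1$ supported in $\mathcal C$, and set
\[
f(x)=\int\phi(xy^{-1})\,d\nu(y),\qquad f'(x)=\int\phi(xy^{-1})\,d\nu'(y).
\]
Then $\int f=1$ and $\int f'\le K$, and $f'(xb)\ge f(x)$ for all $b\in\cB_\theta$. Integrating over $\tau>0$, we find a non-empty open level set $\cE=\{f>\tau\}\subset\mathcal C\cB_1$ with
\[
\vol(\cE\cB_\theta)\le K\vol(\cE),\qquad\vol(\cE)\le(1+\eta)\vol(\cB_1).
\]

If $\theta=1$, then \eqref{eq:BM} gives $K^{1/h}\ge1+(1+\eta)^{-1/h}$. Letting $\eta\to0$ gives $2^h\le K$.

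If $\theta=\frac12$, put $\cE^+=\cE\cB_{1/2}$. Every $x\in\cB_1$ can be written as $b_1^{-1}b_2$ with $b_1,b_2\in\cB_{1/2}$, and then $\cE b_2\subset\cE^+\cap\cE^+x$. Thus $1_{(\cE^+)^{-1}}*1_{\cE^+}\ge\vol(\cE)$ on $\cB_1$, and \eqref{eq:Young} gives
\[
\vol(\cB_1)\vol(\cE)^2\le(4/3^{3/2})^hK^3\vol(\cE)^3.
\]
Letting $\eta\to0$ we obtain $(3^{3/2}/4)^h\le K^3$. Since $(3^{3/2}/4)^{8/3}>2$, this implies $2^h\le K^8$.
\end{proof}

\section{Finite normal subgroups}\label{sec:finite}

To apply Lemma~\ref{lem:mann} we need to control the orbits of a finite normal subgroup. Call a graph \emph{$r$-simply connected} if it becomes simply connected when a disc is attached along each cycle of length at most $r$. The proposition below is close to the results on truncated presentations in \cite{ttB}. We deduce it from the following two theorems.

\begin{theorem}[Breuillard--Tointon {\cite[Theorem 1.1]{bt}}]\label{thm:bt}
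Let $S\ni1$ be a finite symmetric subset of a group. If $|S^{2n+1}|\le K|S^n|$ for some $n$ that is sufficiently large in terms of $K$, then $|S^{2m}|\ll_K|S^m|$ for all $m\ge n$.
\end{theorem}

\begin{theorem}[Zamora {\cite[Theorem 1.5]{zamora}}]\label{thm:zamora}
Let $X_i$ be proper geodesic spaces with discrete isometry groups $G_i$ such that the diameter of $X_i/G_i$ tends to $0$. Suppose that $X_i$ converges in the pointed Gromov--Hausdorff sense to a semi-locally simply connected space $X$. Then $X$ is a nilpotent Lie group with an invariant metric, and $\pi_1(X)$ is a subgroup of a quotient of $\pi_1(X_i)$ for all large $i$.
\end{theorem}

\begin{prop}\label{prop:finite}
Let $K\ge1$, and let $n$ be sufficiently large in terms of $K$. Suppose that $\Gamma$ is $Kn$-simply connected, that $\beta_\Gamma(3n)\le K\beta_\Gamma(n)$, and that $G<\Aut(\Gamma)$ is transitive with finite stabilisers. Then every finite normal subgroup of $G$ has orbits of diameter $O_K(n)$.
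\end{prop}

\begin{proof}
Suppose not. Then there are examples $(\Gamma_i,G_i,n_i)$, with $n_i$ large enough for Theorem~\ref{thm:bt}, and finite subgroups $F_i\lhd G_i$ whose orbits have diameter $D_i$ with $D_i/n_i\to\infty$. Applying Theorem~\ref{thm:bt} to the set of elements of $G_i$ that move a base vertex a distance at most $1$, we get $\beta_{\Gamma_i}(2m)\ll_K\beta_{\Gamma_i}(m)$ for all $m\ge n_i$.

Attach a round hemisphere to $\Gamma_i$ along each cycle of length at most $Kn_i$, and divide the metric by $D_i$. The result is a simply connected proper geodesic space $X_i$ on which $G_i$ acts discretely. The rescaled vertex set is isometrically embedded in $X_i$ and is $o(1)$-dense. By the doubling bound, a subsequence of $(X_i)$ converges to a proper geodesic space $X$ that is doubling, and hence finite-dimensional. By \cite[Proposition 3.6]{fy}, we may assume that $G_i$ and $F_i$ converge to closed groups of isometries $\mathcal G$ and $\mathcal F\lhd\mathcal G$. The group $\mathcal G$ is transitive. The orbits of $\mathcal F$ have diameter $1$, so $\mathcal F$ is compact.

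By the Montgomery--Zippin theorem \cite{mz} (see \cite[Theorem 1.7]{zamora}), $X$ is a manifold and $\mathcal G$ is a Lie group. By Theorem~\ref{thm:zamora}, $X$ is a simply connected nilpotent Lie group, and hence contractible. Fix $x\in X$. Since $X=\mathcal G/\mathcal G_x$ is connected and $\mathcal G_x$ is compact, $\mathcal G$ has finitely many components. The compact group $\mathcal G_x\mathcal F$ therefore lies in a maximal compact subgroup $\mathcal K$, and $X$ is homotopy equivalent to $\mathcal K/\mathcal G_x$. A contractible closed manifold is a point, so $\mathcal K=\mathcal G_x$. Thus $\mathcal F$ fixes $x$, a contradiction.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $k=\lceil n/2\rceil$ in case (a) and $k=n$ in case (b), so that $\beta_\Gamma(n+k)\le K\beta_\Gamma(n)$. We assume throughout that $n$ is large in terms of $K$.

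We first pass to a cover, as in \cite{ttB}. Let $\hat\Gamma\to\Gamma$ be the covering that corresponds to the normal subgroup of $\pi_1(\Gamma)$ generated by the closed paths of length at most $4n$, and let $\hat e$ lie over $e$. Then $\hat\Gamma$ is $4n$-simply connected, and $\beta_{\hat\Gamma}(r)=\beta_\Gamma(r)$ for $r\le2n$. Every automorphism of $\Gamma$ lifts to $\hat\Gamma$. The lifts of the elements of $G$ form a transitive group $\hat G<\Aut(\hat\Gamma)$, and the natural homomorphism $p:\hat G\to G$ is surjective and maps $\hat G_{\hat e}$ onto $G_e$.

Theorem~\ref{thm:growth} (i) gives $\beta_{\hat\Gamma}(rn)\ll_{K,r}\beta_{\hat\Gamma}(n)$ for all $r\in\N$. Let $H_0\lhd\hat G$ be given by Theorem~\ref{thm:tt}, and write $\Gamma_0=\hat\Gamma/H_0$ and $G_0=\hat G/H_0$. The Hirsch length $h$ of $G_0$ is $O_K(1)$. Since
\[
\beta_{\hat\Gamma}(m)\le|H_0(\hat e)|\,\beta_{\Gamma_0}(m)\le\beta_{\hat\Gamma}(m+O_K(n))
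\]
for every $m$, we have $\beta_{\Gamma_0}(3n)\ll_K\beta_{\Gamma_0}(n)$. A closed path in $\Gamma_0$ lifts to a path in $\hat\Gamma$ whose ends lie in one fibre, and this can be closed up by a path of length $O_K(n)$. It follows that $\Gamma_0$ is $O_K(n)$-simply connected.

Let $F$ be the largest finite normal subgroup of $G_0$, and let $H_1$ be its preimage in $\hat G$. By Proposition~\ref{prop:finite}, the orbits of $H_1$ on $\hat\Gamma$ have diameter $O_K(n)$. By Lemma~\ref{lem:mann}, the group $G_1=\hat G/H_1$ has a torsion-free nilpotent normal subgroup $N$ of index at most $g(h)$. The stabiliser of the fibre $\Phi=H_1(\hat e)$ in $G_1$ is the image of $\hat G_{\hat e}$. It is finite, so it meets $N$ trivially, and hence its order $s$ is at most $g(h)$.

We claim that $h\le d$, and may assume for this purpose that $h\ge1$. Let $S_1$ be the finite generating set of $G_1$ consisting of the elements that move $\Phi$ a distance at most $1$ in $\hat\Gamma/H_1$. For $x\in G_1$ and $r\in\N$, put
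\[
w_r(x)=|B(\hat e,r)\cap x\Phi|.
\]
Then $w_r$ is supported on $S_1^r$, and $\sum_xw_r(x)=s\beta_{\hat\Gamma}(r)$. Given $y\in S_1^k$, form the bipartite graph between the fibres $x\Phi$ and $xy\Phi$ in which points at distance at most $k$ are joined. This graph has at least one edge. It is regular, since the two fibres have the same size and $H_1$ is transitive on each. It therefore has a perfect matching, which shows that $w_{n+k}(xy)\ge w_n(x)$.

The level sets $E_\tau=\{x:w_n(x)>\tau\}$ thus satisfy $E_\tau S_1^k\subset\{x:w_{n+k}(x)>\tau\}$. Summing over $\tau=0,1,2,\ldots$, we find a non-empty $E_\tau\subset S_1^n$ with $|E_\tau S_1^k|\le K|E_\tau|$. As there are only $O_K(1)$ possible values of $h$, the claim follows from Proposition~\ref{prop:dim}.

It remains to return to $\Gamma$. The orbits of $p(H_1)\lhd G$ are images of orbits of $H_1$, so they have diameter $O_K(n)$. Let $H$ be the kernel of the action of $G$ on $\Gamma/p(H_1)$. It contains $p(H_1)$ and has the same orbits, which gives (i) and (ii). The group $G/H$ is a quotient of $G_1$, and $N$ is $h$-nilpotent, which gives (iii). The stabiliser of $H(e)$ in $G/H$ is the image of $G_e$. It is therefore a quotient of the stabiliser of $\Phi$ in $G_1$, which gives (v). Finally, (iv) follows from (v) and \cite[Lemma 3.4]{tt}, and (vi) follows from (i) and \cite[Lemmas 5.1--5.3]{tt}.
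\end{proof}

\section{Programmed products in a wreath product}\label{sec:prog}

Before starting on Theorem~\ref{thm:counter}, we describe the plan. Words in our generating set will move a cursor along $\Z$. A large abelian normal subgroup will ensure that almost all of a certain ball comes from words that follow a fixed programme, apart from a limited number of extra letters. In this section we design programmes, in an infinite group $L$, for which the extra letters produce almost nothing new. We need one programme for each possible starting point of the cursor. The difficulty lies at the two ends, where extra letters can reach generators that the programme cannot.

Fix a positive multiple $\kappa$ of $8$. Let $R$ and $J$ be large integers, put $w=\kappa R$, and assume that $J\ge14w$. Write
\[
Y=\{1,\ldots,J\},\qquad W_j=\{1,\ldots,jw\}.
\]
The \emph{height} of $y\in Y$ is $\min(\lceil y/R\rceil,7\kappa+1)$. Thus $W_7$ is divided into $7\kappa$ layers of size $R$, and $Y\setminus W_7$ is a single top layer. Let $\langle a\rangle$ and $\langle c\rangle$ be cyclic of orders $2$ and $3$, and define
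\[
L=(\langle a\rangle*\langle c\rangle)^Y\rtimes\Sym(Y),\qquad B=\langle c\rangle^Y\rtimes\Sym(Y),\qquad\Lambda=\langle a,cac^{-1},c^{-1}ac\rangle^Y.
\]
Then $L=\Lambda\rtimes B$, the group $B$ is finite, and $L$ contains a non-abelian free group.

If $g=vb$ with $v\in\Lambda$ and $b\in B$, we call $v$ the \emph{lamp part} of $g$. The \emph{weight} of $v$ is the size of its support in $Y$. For $W\subset Y$, let $\Lambda(W)=\langle a\rangle^W$. Put
\[
\Sigma=\bigcup_{b\in B}b\Lambda(W_4)b^{-1}.
\]
This consists of the elements of weight at most $4w$ whose non-trivial coordinates lie in $\{a,cac^{-1},c^{-1}ac\}$.

Call an element of $B$ \emph{slow} if it is either a permutation that changes each height by at most $1$, or an element of $\langle c\rangle^{Y\setminus W_7}$. If $b$ is a product of at most $\kappa$ slow elements, then
\begin{equation}\label{eq:slow}
b\Lambda(W_j)b^{-1}\subset\Lambda(W_{j+1})\qquad(j\le6).
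\end{equation}
Define finite subgroups of $L$ by
\begin{gather*}
H_0=\Lambda(W_4)\rtimes\Sym(W_4),\qquad H_1=\Sym(W_7),\qquad H_2=\Sym(W_3),\\
H_3=\langle c\rangle^{Y\setminus W_3}\rtimes\Sym(Y\setminus W_3),\qquad H_4=B,
\end{gather*}
and extend this to all $p\in\Z$ by the rules $H_{-p}=H_p=H_{p+8}$. Let $T_p$ be the set of slow elements of $H_p$, together with the elements of $\Lambda(W_2)$ if $8\mid p$. Each $T_p$ is symmetric and contains the identity.

\begin{lemma}\label{lem:route}
We have $T_p^{30\kappa}=H_p$ for every $p$.
\end{lemma}

\begin{proof}
We use the standard method for routing on a grid (see \cite{acg}). Regard a union of $j$ consecutive intervals of the form $((i-1)R,iR]$ as a grid with $j$ rows. By K\"onig's edge-colouring theorem, every permutation of this grid is the product of a permutation within rows, a permutation within columns, and another permutation within rows. By odd--even transposition sorting, the middle factor is a product of $j$ slow permutations. So $j+2$ slow permutations suffice in total, which deals with $H_1$ and $H_2$. It also deals with $H_0$, since $H_0=(\Lambda(W_2)\Sym(W_4))^2$.

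For $H_3$ and $H_4$, let $I=Y\setminus W_3$ and $I=Y$ respectively. Then
\[
\Sym(I)=\Sym(Y\setminus W_7)\,\Sym(I\cap W_{14})\,\Sym(Y\setminus W_7),
\]
so $\Sym(I)\subset T_p^{14\kappa+4}$. Since $H_p=(\langle c\rangle^{Y\setminus W_7}\Sym(I))^2$ and $28\kappa+10\le30\kappa$, the lemma follows.
\end{proof}

For $p\in\Z$, define the $p$th \emph{block} to be the set of integers in $[32\kappa p,32\kappa p+30\kappa)$. Set $\cT(y)=T_p$ if $y$ lies in the $p$th block, and $\cT(y)=\{1\}$ if $y$ lies in no block. Note that $\cT$ has period $256\kappa$. Put $\ell=672\kappa$.

A \emph{programme starting at $x\in\Z$} is a choice of symmetric sets $\cP(y)\subset\cT(y)$, each containing the identity, for $x\le y<x+\ell$. Its \emph{output} is the product set
\[
\Pi=\cP(x)\cP(x+1)\cdots\cP(x+\ell-1).
\]
Its \emph{perturbed output} $\Pi^+\supset\Pi$ is the set of all products $g_1\cdots g_r$ for which there are integers $y_1,\ldots,y_r\in[x-\kappa,x+\ell+\kappa)$ such that
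\begin{itemize}
\item $g_i\in\cT(y_i)$ for every $i$;
\item $y_j\ge y_i-\kappa$ whenever $i<j$; and
\item for all but at most $\kappa$ values of $i$ we have $x\le y_i<x+\ell$ and $g_i\in\cP(y_i)$.
\end{itemize}

\begin{prop}\label{prop:prog}
Given $\kappa$ and $\eta>0$, we can choose $R$ and $J$ so that for every $x\in\Z$ there is a programme starting at $x$ with $|\Pi|\ge(1-\eta)|\Pi^+|$. This programme may be chosen so that the sets $\cP(y)$ generate $L$.
\end{prop}

\begin{proof}
Let the blocks contained in $[x,x+\ell)$ be those numbered $p_0+1,\ldots,p_1-1$, so that $p_1-p_0\ge21$. By periodicity we may assume that $1\le p_0\le8$. Each of these blocks will be either \emph{active}, meaning that $\cP(y)=T_p$ throughout the block, or \emph{idle}, meaning that $\cP(y)=T_p\cap\Lambda$ throughout the block. At all other positions we take $\cP(y)=\{1\}$. By Lemma~\ref{lem:route}, an active block contributes the whole of $H_p$ to the output.

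Consecutive blocks are separated by gaps of length $2\kappa$. Hence a product defining an element of $\Pi^+$ can involve only the blocks $p_0,\ldots,p_1$, and it involves them in order. It therefore has the form $h_{p_0}\cdots h_{p_1}$, where $h_p\in H_p$ is the product of the letters from the $p$th block. In total, at most $\kappa$ letters from idle blocks lie outside $\Lambda(W_2)$.

We first programme the \emph{opening}, which consists of the blocks $p_0,\ldots,q_0$ for a certain multiple $q_0$ of $8$. In each case we bound the lamp part of $h_{p_0}\cdots h_{q_0}$, and then say which lamp parts the programme itself can produce. Blocks not declared idle are active.

\smallskip\noindent\emph{Case 1: $p_0\le4$.} Take $q_0=8$. Since $h_{p_0}\cdots h_7\in B$, the lamp part lies in $\Sigma$. Conversely, an element of $H_7$ can move $W_4$ onto $W_7\setminus W_3$, which has the same size. Hence every element of $\Sigma$ supported outside $W_3$ is the lamp part of an element of $H_5H_7H_8$, and so is produced by the programme.

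\smallskip\noindent\emph{Case 2: $p_0=5$.} Take $q_0=8$, and make blocks $7$ and $8$ idle. By \eqref{eq:slow}, the lamp part of $h_7h_8$ lies in $\Lambda(W_3)$. This group is normalised by $H_5$ and $H_6$, so it contains the lamp part of $h_5\cdots h_8$. Conversely, the programme produces $H_6\Lambda(W_2)$, and hence every element of $\Lambda(W_3)$ of weight at most $2w$.

\smallskip\noindent\emph{Case 3: $6\le p_0\le8$.} Take $q_0=16$, and make blocks $10,\ldots,15$ idle. By \eqref{eq:slow}, the lamp part of $h_{10}\cdots h_{16}$ lies in $\Lambda(W_5)$. Since $h_{p_0}\cdots h_9\in\Lambda(W_7)\rtimes\Sym(W_7)$, the lamp part of $h_{p_0}\cdots h_{16}$ lies in $\Lambda(W_7)$. Conversely, the programme produces $H_9H_{16}$, and hence every element of $\Lambda(W_7)$ of weight at most $4w$.

\smallskip
We programme the \emph{closing}, consisting of blocks $q_1,\ldots,p_1$, by the same rule read from right to left. This is possible because $H_{-p}=H_p$ and $T_{-p}=T_p$, and the conclusions above then apply to $(h_{q_1}\cdots h_{p_1})^{-1}$. Since $q_0\le p_0+10$ and $q_1\ge p_1-10$, we have $q_0<q_1$. We make all blocks strictly between $q_0$ and $q_1$ active. The product of the corresponding groups $H_p$ is
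\[
B(H_0B)^{\rho_0}=\Sigma^{\rho_0}B,\qquad\text{where }\rho_0=(q_1-q_0)/8-1.
\]
The output contains $B$ and $\Lambda(W_2)$, and these generate $L$.

Let $W$ be $\varnothing$, $W_3$ or $W_7$ according as the opening is in Case 1, 2 or 3, and define $W'$ in the same way for the closing. Let $\rho$ be $\rho_0$ plus the number of ends in Case 1, and put $f=4w\rho$. As $B$ normalises $\Sigma$, we have shown that
\begin{equation}\label{eq:upper}
\Pi^+\subset\Lambda(W)\,\Sigma^\rho B\,\Lambda(W').
\end{equation}
We have also shown that $\Pi$ contains $vsbv'$ whenever
\begin{itemize}
\item $v\in\Lambda(W)$ and $v'\in\Lambda(W')$ have weights at most $\frac47|W|$ and $\frac47|W'|$ respectively;
\item $b\in B$ satisfies $bW_7\cap W_7=\varnothing$; and
\item $s\in\Sigma^\rho$ has weight exactly $f$ and is supported outside $W_7\cup bW_7$.
\end{itemize}
Indeed, $s$ is then a product of $\rho$ elements of $\Sigma$ with disjoint supports. A Case 1 opening can supply the first of these, and a Case 1 closing can supply the last, conjugated by $b^{-1}$.

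These products $vsbv'=vs(bv'b^{-1})b$ are distinct, because $v$, $s$ and $bv'b^{-1}$ are supported in disjoint sets that depend only on $b$. By the law of large numbers, we can fix $R$ so that a proportion at least $1-\eta/2$ of the pairs $(v,v')$ satisfy the first condition. Now let $J\to\infty$. A proportion $1-o(1)$ of the elements $b\in B$ satisfy the second condition, and for each of them there are $3^f\binom{J-14w}f$ choices of $s$.

On the other hand, every element of $\Sigma^\rho$ is a product of at most $f$ conjugates of $a$, each placed at a single point of $Y$. Only $o(J^f)$ such products involve fewer than $f$ distinct points. Hence $|\Sigma^\rho|\le(1+o(1))3^f\binom Jf$, and comparison with \eqref{eq:upper} gives $|\Pi|\ge(1-\eta)|\Pi^+|$ for large $J$. By periodicity there are only finitely many values of $x$ to consider, so the same $R$ and $J$ work for all of them.
\end{proof}

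\section{Slowly growing balls in non-amenable groups}\label{sec:counter}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $\kappa$ be the largest multiple of $8$ with $672.25\kappa\le n$. In the notation of Section~\ref{sec:prog}, for large $n$ we have
\[
\ell+\kappa/4\le n\qquad\text{and}\qquad\lceil1.001n\rceil\le673\kappa=\ell+\kappa.
\]
Put $m=768\kappa$, which is a period of $\cT$. Apply Proposition~\ref{prop:prog}, with a small $\eta$ to be specified below. For $0\le x<m$, write $\cP_x$, $\Pi_x$ and $\Pi_x^+$ for the resulting programme and its two outputs.

We first construct the abelian group that enforces the programmes. Call a subset of $\{0,\ldots,\ell-1\}\times\Z/m\Z$ \emph{complete} if it contains $\{(i,u+i):0\le i<\ell\}$ for some $u$, and let $\cZ$ be the family of all subsets that are not complete. For a large integer $q$, put $Q=(\Z/q\Z)^{\cZ}$. Let $Q_{i,y}<Q$ consist of the elements supported on $\{Z\in\cZ:(i,y)\notin Z\}$. Every $Z\in\cZ$ omits some pair $(i,i)$, so
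\begin{equation}\label{eq:bulk}
Q_{0,0}+Q_{1,1}+\cdots+Q_{\ell-1,\ell-1}=Q.
\end{equation}

Now form the group $(Q\times L^{\Z/m\Z})\rtimes\langle t\rangle$, where $t$ has infinite order. Here $t$ acts on $L^{\Z/m\Z}$ by $(tft^{-1})_x=f_{x+1}$. It acts on $Q$ by translating the members of $\cZ$ in the second coordinate, so that $tQ_{i,y}t^{-1}=Q_{i,y+1}$. For $0\le i<\ell$, let $F_i$ be the Cartesian product of $Q_{i,0}$ with the subset of $L^{\Z/m\Z}$ whose factor in coordinate $x+i$ is $\cP_x(x+i)$, for each $0\le x<m$. Thus the $x$-coordinate of $t^yF_it^{-y}$ always lies in $\cT(x+y)$, and it equals $\cP_x(x+i)$ when $y=i$. Set
\[
S=\{1\}\cup\bigcup_{i=0}^{\ell-1}(F_it\cup t^{-1}F_i).
\]
This is a finite symmetric set containing $t$. The group it generates contains every $F_i$, and hence contains $L$ as a coordinate subgroup. In particular, it contains a non-abelian free group.

Define
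\[
\Omega=\Big(Q\times\prod_x\Pi_x\Big)t^\ell,\qquad\Omega^+=\Big(Q\times\prod_x\Pi_x^+\Big)t^\ell.
\]
By \eqref{eq:bulk} we have $\Omega=F_0tF_1t\cdots F_{\ell-1}t\subset S^\ell$. Since $|\Omega|\ge(1-\eta)^m|\Omega^+|$, we may choose $\eta$, in terms of $\kappa$ only, so that
\begin{equation}\label{eq:eta}
(2\kappa+1)^2|\Omega^+\setminus\Omega|\le|\Omega|.
\end{equation}

Consider a word of length $r\le\ell+\kappa$ in $S\setminus\{1\}$, representing an element $g$. The exponents of $t$ define a nearest-neighbour walk $0=z_0,z_1,\ldots,z_r$ on $\Z$. If the $j$th step crosses the edge $\{y_j,y_j+1\}$, then
\[
g=(t^{y_1}f_1t^{-y_1})\cdots(t^{y_r}f_rt^{-y_r})\,t^{z_r}
\]
for some $f_j\in F_{i_j}$. Call $\{(i_j,y_j\bmod m):1\le j\le r\}$ the \emph{trace} of the word.

If the trace is some $Z\in\cZ$, then the $Z$-coordinate of the $Q$-component of $g$ is zero. The image of $S^{\ell+\kappa}$ modulo $Q$ does not depend on $q$. Such words therefore represent at most $Cq^{|\cZ|-1}$ elements, with $C$ independent of $q$. We fix $q\ge C$, so that this number is at most $|Q|\le|S^n|$.

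Suppose instead that the trace is complete. The $y_j$ form an interval of at most $\ell+\kappa<m-1$ integers. Hence there is $u\in\Z$ such that each pair $(i,u+i)$ with $0\le i<\ell$ occurs as $(i_j,y_j)$ for some $j$. After inverting the word if necessary, we may assume that the walk visits $u$ and later visits $u+\ell$. This part of the walk contains at least $\ell$ steps to the right, and the whole walk has at most $\kappa$ other steps. It follows that
\[
|u|\le\kappa,\qquad|z_r-u-\ell|\le\kappa,\qquad-\kappa\le y_j-u<\ell+\kappa,
\]
and that $y_{j'}\ge y_j-\kappa$ whenever $j<j'$. Moreover, $y_j-u=i_j$ for all but at most $\kappa$ values of $j$.

For each $x$, the positions $x+y_j-u$ therefore witness that the $x$-coordinate of $\prod_jt^{y_j-u}f_jt^{u-y_j}$ lies in $\Pi_x^+$. Hence $g$ lies in
\[
\Xi=\bigcup_{|u|,|u'|\le\kappa}t^u\Omega^+t^{u'}.
\]
Allowing for the possible inversion, we conclude that $|S^{\ell+\kappa}|\le2|\Xi|+|S^n|$.

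Finally, $t^u\Omega t^{u'}\subset S^n$ whenever $|u|,|u'|\le\kappa/8$, and the square $[-\kappa,\kappa]^2$ is covered by $64$ integer translates of $[-\kappa/8,\kappa/8]^2$. Together with \eqref{eq:eta}, this gives
\[
|\Xi|\le64|S^n|+(2\kappa+1)^2|\Omega^+\setminus\Omega|\le65|S^n|.
\]
Therefore $|S^{\lceil1.001n\rceil}|\le|S^{\ell+\kappa}|\le131|S^n|$, as required.
\end{proof}

\end{document}
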